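\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb}
\title{Categorical characters and Morava $E$-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Exa}[Thm]{Example}

\newcommand{\on}{\operatorname}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\bA}{\mathbb A}
\newcommand{\mV}{\mathcal V}
\newcommand{\mB}{\mathcal B}
\newcommand{\mX}{\mathcal X}
\newcommand{\mO}{\mathcal O}
\newcommand{\mM}{\mathcal M}
\newcommand{\oM}{\overline{\mathcal M}}
\newcommand{\Cat}{\on{Cat}}
\newcommand{\Mot}{\on{Mot}}
\newcommand{\Perf}{\on{Perf}}
\newcommand{\Tr}{\on{Tr}}
\newcommand{\tr}{\on{tr}}
\newcommand{\ch}{\on{ch}}
\newcommand{\rk}{\on{rk}}
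\newcommand{\id}{\on{id}}
\newcommand{\Hom}{\on{Hom}}
\newcommand{\Ind}{\on{Ind}}
\newcommand{\THH}{\on{THH}}
\newcommand{\TC}{\on{TC}}
\newcommand{\sat}{\mathrm{sat}}

\begin{document}

\begin{abstract}
Ganter and Kapranov showed that the $2$-character of a group action on a category behaves under induction like a Hopkins--Kuhn--Ravenel character. We prove that it is one. To an action of a finite group $G$ on any smooth and proper dg category of characteristic $0$ we attach a class in the second Morava $E$-theory of $BG$. This class respects sums, products, induction and power operations, and its character is the $2$-character of the action, formed with Hochschild homology. We prove an analogous theorem at every chromatic level. We also find that the secondary $K$-theory of a field of characteristic $0$ has height exactly two.
\end{abstract}
\maketitle

\section{Introduction}

The purpose of this paper is to identify two generalizations of group characters, one from homotopy theory and one from the theory of $2$-categories.

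Let $G$ be a finite group and $E$ a Morava $E$-theory of height $n$ at a prime $p$. Hopkins, Kuhn and Ravenel \cite{HKR} assign to $y\in E^0(BG)$ a function $\ch(y)$ of $n$ commuting elements of $p$-power order. The transfer from a subgroup $H$ takes such a function $\chi$ to
\begin{equation}\label{ind}
(g_1,\dots,g_n)\longmapsto\frac1{|H|}\sum_{s\in G,\ s^{-1}\underline g s\in H^n}\chi(s^{-1}g_1s,\dots,s^{-1}g_ns).
\end{equation}
Ganter and Kapranov \cite{GK} obtain a function $\chi_\mV$ of two commuting elements from an action of $G$ on a linear category $\mV$, by taking a trace twice. Their main theorem computes the trace of an induced action, and shows that $\chi_\mV$ obeys \eqref{ind} with $n=2$.

\medskip

Both formulas have since been extended. On the categorical side there are explicit formulas \cite{Os}, and versions for $2$-groups \cite{RW,HXZ} and for $3$-representations \cite{Wa}. There are also general theories of traces and induced characters \cite{BZN,HSS,CCRY,PW}. On the topological side, transchromatic characters commute with integration over $\pi$-finite spaces \cite{BM}, and Ragimov has shown that they are universal with this property \cite{Rag}.

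These results make the analogy closer, but they do not provide a map from $2$-representations to $E$-theory which preserves characters. We construct such a map. Let $\mV$ be a smooth and proper dg category with $G$-action, over a field of characteristic $0$. We define a class
$$e(\mV)\in E^0(BG),$$
where $E$ has height two and does not depend on $G$ or $\mV$. Our main result, Theorem \ref{main}, says that $e$ commutes with restriction, induction, sums, products and power operations, and that
\begin{equation}\label{eq}
\ch(e(\mV))(g,h)=\chi_\mV(g,h)
\end{equation}
for all commuting $g,h$ of $p$-power order. Here the roots of unity on the two sides are identified once and for all. The agreement of the two induction formulas is thus a consequence of an equality of characters.

For $2$-vector spaces, every $2$-representation is a sum of ones induced from cocycles \cite{GK}, and one could approach $e$ through twists of $E$-theory as in \cite{SW}. No such classification is available in general. We define $\chi_\mV$ by Hochschild homology, as in \cite{BZN,HSS}. On $2$-vector spaces this is the definition of \cite{GK}, and beyond them the change is necessary (Example \ref{P1}).

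\medskip

The proof has two parts. The first is an elementary rigidity theorem: a natural multiplicative theory of $n$-class functions is determined, up to $GL_n(\ZZ_p)$, by its averages. The second is a tensor functor from smooth and proper categories to perfect modules over a Morava $E$-theory $R$ of height one. Algebraic $K$-theory then leads from $R$ to height two.

The rigidity theorem also yields the analogue of \eqref{eq} at height $n+1$, for actions of $G$ on perfect modules over an $E$-theory of height $n$ (Theorem \ref{higher}). The tensor functor shows that secondary $K$-theory, which To\"en and Vezzosi \cite{TV} introduced with elliptic cohomology in mind, has height two (Corollary \ref{K2}).

\medskip

The closest earlier comparison known to us is due to Ben-Moshe, Carmeli, Schlank and Yanovski \cite{Card}. They use a map $K(E_n)\to E_{n+1}$ to compare cardinalities of $\pi$-finite spaces, that is, averages of trivial representations. We borrow this idea. The method behind our tensor functor, including the expectation that it produces an \'etale realization, is due to Efimov and Scholze, see \cite{Ef,MW}. It rests on the main theorem of Efimov's preprint \cite{Ef}. We know no reference for the properties of the functor that we need, so we prove them.

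\section{Background on Morava $E$-theory}

Groups are finite, the prime $p$ is fixed, and categories are $\infty$-categories. By a Morava $E$-theory we mean the Lubin--Tate ring spectrum of a formal group of height $n\geq1$ over an algebraically closed field of characteristic $p$.

\subsection{Generalized characters}
Let $E$ be a Morava $E$-theory of height $n$. Let $D_E$ be the union of its rings of Drinfeld level structures, a domain of characteristic $0$. We view commuting $n$-tuples of elements of $p$-power order as continuous homomorphisms $\alpha:\ZZ_p^n\to G$. The character map of \cite{HKR} is a natural ring homomorphism $\ch$ from $E^0(BG)$ to the $D_E$-valued functions of $\alpha$. Each $\gamma\in GL_n(\ZZ_p)$ determines an automorphism $\gamma_*$ of $D_E$ such that
\begin{equation}\label{gal}
\ch(y)(\alpha\gamma)=\gamma_*\bigl(\ch(y)(\alpha)\bigr).
\end{equation}
After extending scalars to $D_E[1/p]$, the map $\ch$ is an isomorphism onto the conjugation invariant functions, and it takes transfers to \eqref{ind} \cite[Thms.~C, D]{HKR}.

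By ambidexterity \cite{HL}, every homomorphism $f:H\to G$ has a transfer $f_!:E^0(BH)\to E^0(BG)$. For $G=1$ we write it as $\int_{BH}$. If $A$ is an abelian $p$-group, then
\begin{equation}\label{int}
\int_{BA}y=\frac1{|A|}\sum_{\alpha\in A^n}\ch(y)(\alpha).
\end{equation}
Indeed, for the diagonal $\Delta:A\to A\times A$ we have $(\int_{BA}\otimes\id)(\Delta_!1)=1$. By \eqref{ind}, the character of $\Delta_!1$ is $|A|$ times the characteristic function of the diagonal. Hence every delta function on $A^n$ has integral $1/|A|$.

\subsection{Algebraic $K$-theory}\label{Kfacts}
We use the following three results. In them $R$ is a Morava $E$-theory of height $n$.

\medskip\noindent
(K1) \emph{There is an $\mathbb E_\infty$-map $\nu:K(R)\to E$ to some Morava $E$-theory of height $n+1$} (\cite[Thm.~A]{Yu}, \cite[Thm.~D]{BSY}).

Given $\nu$, a functor $V:BG\to\Perf(R)$ has a class $[V]\in E^0(BG)$, namely
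$$BG\to\Perf(R)^\simeq\to\Omega^\infty K(R)\to\Omega^\infty E.$$

\medskip\noindent
(K2) \emph{Let $f:H\to G$ have a $p$-group as kernel. For $V:BH\to\Perf(R)$, the $K(n)$-local left Kan extension $f_!V$ takes values in $\Perf(R)$, and $[f_!V]=f_![V]$. For the trivial group, $[V]$ is the integer $\rk V$, the trace of the identity of $V$.}

This is the descent theorem of \cite{CMNN,Desc} in the form of \cite[\S2]{Card}. It is shown there that $L_{T(n+1)}K$ is a $p$-typically $\infty$-semiadditive functor on $L_n^f$-local stable categories with colimits over $\pi$-finite $p$-spaces, and that $\Perf(R)$ is such a category. Such functors commute with integration of families of morphisms \cite[\S3.2]{CSY}. One applies this to the family $V\otimes-$, whose integral along $f$ is $f_!V\otimes-$ \cite{BMSch}.

\medskip\noindent
(K3) \emph{If a $p$-group $N$ acts on a small idempotent complete $\mathbb Q$-linear stable category $\mB$, then $K(\mB)_{hN}\to K(\mB_{hN})$ is a $T(1)$-equivalence} \cite[Thm.~C, Prop.~4.1]{CMNN}.

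\section{$2$-representations and their characters}

\subsection{Main definitions}
Let $k$ be a field of characteristic $0$. Whenever we speak of characters, we assume that it contains all roots of unity. Write $\Cat_k$ for the symmetric monoidal category of small idempotent complete $k$-linear stable categories. Its dualizable objects are the smooth and proper, or \emph{saturated}, categories. They form a full subcategory $\Cat_k^\sat$.

An endofunctor $g$ of a saturated category $\mV$ has a symmetric monoidal trace $\Tr(g)\in\Perf(k)$. It is the Hochschild homology complex of $\mV$ with coefficients in $g$.

\begin{Def}
A \emph{$2$-representation} of $G$ is a functor $\mV:BG\to\Cat_k^\sat$. Its traces form a functor $\Tr\mV:\Lambda(G)\to\Perf(k)$ on the inertia groupoid of $G$. Its \emph{$2$-character} is the function
$$\chi_\mV(g,h)=\sum_i(-1)^i\on{Trace}\bigl(h\mid H_i\Tr(g)\bigr),\qquad gh=hg.$$
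\end{Def}

The functor $\Tr$ respects restrictions, sums and tensor products, and $g$ acts trivially on $H_*\Tr(g)$, see \cite[\S2]{HSS}. In particular $\chi_{\mV\otimes\mV'}=\chi_\mV\chi_{\mV'}$. On pairs of $p$-power order, $\chi_\mV$ takes values in $\ZZ[\mu_{p^\infty}]\subset k$.

\subsection{Examples}

\begin{Exa}[$2$-vector spaces]\label{2vect}
Let $G$ act on $\Perf(k)^n$ by matrices of vector spaces. Then $\Tr(g)$ is the sum of the diagonal entries, and $\chi_\mV$ is the $2$-character of \cite{GK}. For $n=1$ it is the commutator pairing of a cocycle. So every element of $\mu_{p^\infty}$ is a value of a $2$-character of a $p$-group.
\end{Exa}

\begin{Exa}[Varieties]
If $G$ acts on a smooth projective variety $X$, then $\Perf(X)$ is a $2$-representation, and so is each of its $G$-stable admissible subcategories. One may also twist by an equivariant gerbe, or let $G$ act by Fourier--Mukai functors.
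\end{Exa}

\begin{Exa}[The cohomological trace]\label{P1}
In the derived setting, the trace of \cite{GK} is $\on{Ext}^\bullet(\id,g)$, computed with kernels. Let a generator $g$ of $\ZZ/p$ act on $\mathbb P^1$ by a root of unity $\zeta\neq1$, and let $\chi$ be the $2$-character formed with this trace. The graph of $g$ meets the diagonal transversally in two points, so $\chi(g,1)=-2$. The Hochschild cohomology of $\mathbb P^1$ is $k\oplus\mathfrak{sl}_2[-1]$, so $\chi(1,g)=-\zeta-\zeta^{-1}\neq-2$. By \eqref{gal}, no class in $E$-theory has this character.
\end{Exa}

\subsection{Induced $2$-representations}
For any homomorphism $f:H\to G$, let $f_!$ be left Kan extension along $Bf$. For an inclusion this is the induction of \cite{GK}. The following form of their theorem is essentially known, compare \cite{CCRY,PW}.

\begin{Prop}\label{induced}
If $\mV$ is a $2$-representation of $H$, then $f_!\mV$ is saturated and $\Tr(f_!\mV)\simeq\Lambda(f)_!\Tr\mV$. In particular,
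\begin{equation}\label{avg}
\chi_{\mV_{hH}}(1,1)=\frac1{|H|}\sum_{ab=ba}\chi_\mV(a,b).
\end{equation}
\end{Prop}

\begin{proof}
First let $G=1$. The functor $i:\mV\to\mV_{hH}$ has generating image. Its right adjoint $r$ satisfies $ri=\bigoplus_{a\in H}a$ and $(ir)_{hH}=\id$. The first identity shows that $\mV_{hH}$ is proper. As $|H|$ is invertible, the second shows that the diagonal bimodule of $\mV_{hH}$ is a retract of the bimodule induced from the diagonal of $\mV$. So $\mV_{hH}$ is smooth. The two identities also give the usual orbifold decomposition \cite{Ba,No}: the natural map
$$\Bigl(\bigoplus_{a\in H}\Tr(a)\Bigr)_H\longrightarrow\Tr(\id_{\mV_{hH}})$$
is an equivalence. Taking Euler characteristics gives \eqref{avg}.

In general, $f_!\mV$ is a finite sum of copies of $\mV_{h\ker f}$, hence saturated. The unit $\mV\to f^*f_!\mV$ gives a map $c:\Lambda(f)_!\Tr\mV\to\Tr(f_!\mV)$, compatible with composition and base change. To test $c$ at $g$ we may therefore assume $G=\langle g\rangle$. The first case, applied to $H$ and to $G$, shows that $c$ is an equivalence on $G$-coinvariants. At the object $g$, the element $g$ acts trivially on the homology of both sides. So $c$ is an equivalence there.
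\end{proof}

\section{Class functions and their averages}

Let $S$ be a contravariant functor from finite groups to monoids. The example to keep in mind is the set of equivalence classes of $2$-representations, under $\otimes$. Put $A_m=(\ZZ/p^m)^n$, and let $\Omega$ be a field of characteristic $0$.

\begin{Def}
An \emph{$n$-character theory} on $S$ assigns an element $\chi_x(\alpha)\in\Omega$ to each $x\in S(G)$ and $\alpha:\ZZ_p^n\to G$, in such a way that
$$\chi_1=1,\qquad\chi_{xy}=\chi_x\chi_y,\qquad\chi_{f^*x}(\alpha)=\chi_x(f\alpha).$$
\end{Def}

\begin{Thm}[Rigidity]\label{rigid}
Let $\chi$ and $\psi$ be $n$-character theories on $S$. Assume that $\sum_\alpha\chi_x(\alpha)=\sum_\alpha\psi_x(\alpha)$ for all $m$ and all $x\in S(A_m)$. Then there is $\gamma\in GL_n(\ZZ_p)$ such that $\psi_x(\alpha)=\chi_x(\alpha\gamma)$ for all $G$, $x$ and $\alpha$.
\end{Thm}

\begin{proof}
Fix $m$ and identify $\Hom(\ZZ_p^n,A_m)$ with $\on{End}(A_m)$. For $u\in\on{End}(A_m)$, the maps $\chi^u:x\mapsto\chi_x(u)$ and $\psi^u:x\mapsto\psi_x(u)$ are homomorphisms from $S(A_m)$ to the multiplicative monoid of $\Omega$. By assumption $\sum_u\chi^u=\sum_u\psi^u$. Distinct homomorphisms are linearly independent by the Dedekind--Artin lemma, and $\Omega$ has characteristic $0$. So the same homomorphisms occur in both sums.

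Choose $a,b$ with $\psi^1=\chi^a$ and $\chi^1=\psi^b$. Naturality gives
$$\psi^u=\chi^{ua},\qquad\chi^u=\psi^{ub}=\chi^{uba}\qquad\text{for all }u.$$
Some positive power $\epsilon$ of $ba$ is idempotent, and $\chi^u=\chi^{u\epsilon}$. The restriction of $a$ to the summand $\epsilon A_m$ is a split injection. Complements to $\epsilon A_m$ and $a\epsilon A_m$ are free $\ZZ/p^m$-modules of the same rank. Hence there is an automorphism $c$ of $A_m$ with $c\epsilon=a\epsilon$, and
$$\psi^1=\chi^a=\chi^{a\epsilon}=\chi^{c\epsilon}=\chi^c.$$

The finite sets $\Gamma_m=\{c\in GL_n(\ZZ/p^m):\psi^1=\chi^c\}$ are thus nonempty. By naturality for $A_{m+1}\to A_m$, reduction maps $\Gamma_{m+1}$ to $\Gamma_m$. Choose $\gamma$ in their inverse limit. Every $\alpha$ factors through some $A_m$, and the claim follows by naturality.
\end{proof}

\begin{Cor}\label{criterion}
Let $E$ have height $n$, let $e:S(G)\to E^0(BG)$ be a natural map of multiplicative monoids, and let $\chi$ be an $n$-character theory on $S$. Assume that for all $m$ and all $x\in S(A_m)$,
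$$\int_{BA_m}e(x)\qquad\text{and}\qquad\frac1{|A_m|}\sum_\alpha\chi_x(\alpha)$$
are the same integer. Let $F\subset\Omega$ be the subring generated by the values of $\chi$. Then there is a unique ring embedding $\iota:F\to D_E$ such that $\ch(e(x))=\iota\circ\chi_x$ for all $G$ and $x$.
\end{Cor}

\begin{proof}
Enlarge $\Omega$ so that it contains $D_E$. By \eqref{int}, the theorem applies to $\chi$ and $\psi=\ch\circ e$. So $\chi_x(\alpha)=\psi_x(\alpha\gamma^{-1})$, and in particular $F\subset D_E$. By \eqref{gal}, $\psi_x(\alpha)=\gamma_*(\chi_x(\alpha))$. Take $\iota=\gamma_*|_F$. It is unique because it is prescribed on generators.
\end{proof}

\section{The $p$-adic realization of a saturated category}

\subsection{Statement}
Let $U:\Cat_k\to\Mot_k$ be the universal localizing invariant which preserves filtered colimits. It is symmetric monoidal, and the unit of $\Mot_k$ is compact and corepresents nonconnective $K$-theory \cite[\S5]{HSS}. The same notation applies over any commutative ring. Let $\Mot_k^\sat$ be the thick subcategory generated by the motives of saturated categories.

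\begin{Thm}\label{real}
For any field $k$ of characteristic $0$ there are a Morava $E$-theory $R$ of height one and an exact symmetric monoidal functor $\Phi:\Mot_k^\sat\to\Perf(R)$. Writing $\Phi(\mV)$ for $\Phi(U\mV)$, we have:
\begin{enumerate}
\item[(a)] $\rk\Phi(\mV)$ is the Euler characteristic of $\Tr(\id_\mV)$;
\item[(b)] $\Phi(f_!\mV)\simeq f_!\Phi(\mV)$ whenever the kernel of $f$ is a $p$-group.
\end{enumerate}
\end{Thm}

Base change preserves traces and colimits. We may therefore replace $k$ by a complete algebraically closed nonarchimedean extension $C$ of $\mathbb Q_p$ into which it embeds. The difficulty is that a saturated category over $C$ need not have a saturated model over the valuation ring $\mO$ of $C$.

\subsection{Reminder on topological cyclic homology}
Let $\mO^\flat\subset C^\flat$ be the tilt of $\mO\subset C$. The field $C^\flat$ is complete and algebraically closed of characteristic $p$. Put $A_{\inf}=W(\mO^\flat)$. By \cite[\S6]{BMS},
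$$\pi_*\TC^-(\mO;\ZZ_p)=A_{\inf}[u,v]/(uv-\xi),\qquad|u|=2,\quad|v|=-2,$$
where $\xi$ reduces to a nonzero nonunit of $\mO^\flat$. Moreover, $\TC^-(\mB;\ZZ_p)/v\simeq\THH(\mB;\ZZ_p)$ for $\mB\in\Cat_\mO$. Put
$$\bA=\TC^-(\mO;\ZZ_p)[u^{-1}],\qquad\pi_*\bA=A_{\inf}[u^{\pm1}].$$
Let $\mM$ be the category of $(p,\xi)$-complete $\bA$-modules, with the completed tensor product $\otimes$. We define
$$T:\Cat_\mO\to\mM,\qquad T(\mB)=\TC^-(\mB;\ZZ_p)[u^{-1}]^\wedge_{(p,\xi)}.$$
Then $T(\mB)/(p,\xi)=\THH(\mB)[u^{-1}]/p$. As a functor to $\THH(\mO)$-modules, $\THH$ is symmetric monoidal, localizing, and preserves filtered colimits. Equivalences in $\mM$ are detected modulo $(p,\xi)$, so $T$ has the same three properties.

The trace map $ku_p^\wedge\simeq K(\mO;\ZZ_p)\to\TC^-(\mO;\ZZ_p)$ takes the Bott element to $\varpi u$, where $\varpi$ also reduces to a nonzero nonunit of $\mO^\flat$ \cite[\S1.3.2]{HN}. Modulo $p$, inverting $v_1$ is therefore the same as inverting $\xi$. So $K(1)$-localization on $\mM$ is the functor
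$$\Psi(M)=M[\xi^{-1}]^\wedge_p.$$
The ring $R=\Psi(\bA)$ is even periodic and $K(1)$-local, with $\pi_0R=W(C^\flat)$. It is thus a Morava $E$-theory of height one. We regard $\Psi$ as an exact lax symmetric monoidal functor to $K(1)$-local $R$-modules.

\subsection{Negligible modules}
Call $M\in\mM$ \emph{negligible} if some power of $\xi$ is null as an endomorphism of $M/p$. The negligible modules form a thick tensor ideal, which is killed by $\Psi$. Let $\oM$ be the idempotent completion of the Verdier quotient by this ideal. It is symmetric monoidal, and $\Psi$ descends to a lax symmetric monoidal functor on it \cite[Thm.~I.3.6]{NS}. (As usual, quotients and ind-completions of large categories are formed after bounding the objects by a large regular cardinal.)

\begin{Lem}\label{negl}
If $\mB$ is linear over $\mO/p^m$, then $T(\mB)$ is negligible.
\end{Lem}

\begin{proof}
The ring $T(\mO/p^m)$ is an algebra over $K(\ZZ/p^m)$, and the latter is $K(1)$-acyclic \cite[Thm.~1.1]{BCM}. Hence some power $\xi^a$ is divisible by $p$ in $\pi_0T(\mO/p^m)$. Now $T(\mB)$ is a module over this ring, and $p^2$ is null on $T(\mB)/p$. So $\xi^{2a}$ is null on it as well.
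\end{proof}

The next lemma is a version of the Cartan--Serre argument that a Banach space with compact identity is finite-dimensional.

\begin{Lem}\label{finite}
Let $M\in\oM$ be dualizable. Then $\Psi(M)$ is a perfect $R$-module, and $\Psi(M)\otimes_R\Psi(N)\to\Psi(M\otimes N)$ is an equivalence for all $N\in\oM$.
\end{Lem}

\begin{proof}
Both claims pass to retracts. Replacing $M$ by $M\oplus\Sigma M$, and similarly for $N$, we may assume that $M$, its dual $M'$, and $N$ come from $\mM$. Put $P=M/p$. Since $\pi_1(\bA/p)=0$, the endomorphism $p$ of $\bA/p$ is null. In particular, the homotopy groups of any module of the form $Y/p$ are $\mO^\flat$-modules.

\emph{Step 1: lifting the duality.} For $X,Y\in\mM$ we have
\begin{equation}\label{hom}
[X,Y/p]_{\oM}=[X,Y/p]_\mM[\xi^{-1}].
\end{equation}
Indeed, the maps in the system $Y/p\xrightarrow{\xi}Y/p\xrightarrow{\xi}\cdots$ have negligible cones. For negligible $J$, the colimit of the groups $[J,Y/p]=[\Sigma^{-1}J/p,Y]$ along this system is zero. So the system computes maps to $Y/p$ in the quotient.

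Reducing the duality data modulo $p$ gives maps
$$c:\bA\to M'\otimes P,\qquad\varepsilon:P\otimes M'\to\bA/p$$
in $\oM$. By the triangle identity, $(\varepsilon\otimes1)(1\otimes c)$ is the map
$$j:P=\bA/p\otimes M\longrightarrow\bA/p\otimes P$$
induced by $M\to P$. This map exists in $\mM$, and has a retraction $\rho$ there because $p$ is null on $\bA/p$. By \eqref{hom} we may multiply $c$ and $\varepsilon$ by powers of $\xi$ so that they are maps in $\mM$ and satisfy
\begin{equation}\label{zig}
\rho\,(\varepsilon\otimes1)(1\otimes c)=\xi^a\cdot\id_P\quad\text{in }\mM
\end{equation}
for some $a$.

\emph{Step 2: finite generation up to bounded torsion.} Put $P'=P/\xi^{a+2}$. Since $p$ and $\xi$ act nilpotently on $P'$, the product $M'\otimes P'$ needs no completion. So the image of $c$ in $\pi_0(M'\otimes P')$ lifts to $\pi_0(M'\otimes Q)$, for some perfect $\bA$-module $Q$ mapping to $P'$. By \eqref{zig}, the composite $P\xrightarrow{\xi^a}P\to P'$ factors through $Q/p$. The groups $\pi_i(Q/p)$ are finitely presented, because the valuation ring $\mO^\flat$ is coherent. Let $H=\pi_iP$. As $H/\xi^{a+2}H$ embeds in $\pi_iP'$, the module $\xi^aH/\xi^{a+2}H$ is a subquotient of some $(\mO^\flat)^r$.

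Every ideal $I\subset\mO^\flat$ contains a principal ideal which contains $\xi^{1/r}I$. Filtering by coordinates, we see that every submodule $Z\subset(\mO^\flat)^r$ contains a finitely generated submodule which contains $\xi Z$. The same then holds for subquotients. So there is a finitely generated $H_0\subset H$ with
$$\xi^{a+1}H\subset H_0+\xi^{a+2}H.$$
The modules $H$ and $\mO^\flat$ are derived $\xi$-complete, and this property passes to images and cokernels. Thus $\xi^{a+1}(H/H_0)$ is derived complete and $\xi$-divisible, hence zero.

\emph{Step 3: conclusion.} Being finitely generated over a valuation ring, $H_0$ is the sum of a finite free module and a module killed by a power of $\xi$. Choosing bases of the free parts for $i=0,1$, we get a cofibre sequence
$$(\bA/p)^{r_0}\oplus\Sigma(\bA/p)^{r_1}\longrightarrow P\longrightarrow J,$$
in which $\pi_*J$ is an $\mO^\flat$-module killed by a power of $\xi$. So $\Psi(J)=0$, and each $\pi_i(\Psi(M)/p)$ is finite-dimensional over $C^\flat$. By $p$-completeness, each $\pi_i\Psi(M)$ is finitely generated over the discrete valuation ring $W(C^\flat)$. Hence $\Psi(M)$ is perfect.

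Any $\mO^\flat$-module has flat dimension at most $1$ over $\mO^\flat$, and so at most $2$ over $A_{\inf}$. By the Tor spectral sequence, the homotopy of the uncompleted product $J\otimes_\bA N$ is killed by a power of $(p,\xi)$. This product is therefore complete, and $\Psi(J\otimes N)=0$. So the K\"unneth map is an equivalence for $J$. It is also one for $\bA/p$, hence for $P$, and hence, by $p$-completeness, for $M$.
\end{proof}

\subsection{Proof of Theorem \ref{real}}
Efimov's theorem \cite{Ef} says that $\Mot_\mO$ is rigid. We use it through the following consequence, due to Efimov and Scholze \cite[\S1.1]{MW}: \emph{the colimit preserving symmetric monoidal functor $T:\Mot_\mO\to\mM$ lifts, along $\on{colim}:\Ind(\mM)\to\mM$, to a colimit preserving symmetric monoidal functor $T^{\rm ref}:\Mot_\mO\to\Ind(\mM)$.} Let $\Theta$ be the composite
$$\Cat_\mO\xrightarrow{\ U\ }\Mot_\mO\xrightarrow{\ T^{\rm ref}\ }\Ind(\mM)\longrightarrow\Ind(\oM).$$

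Let $\mX$ be the kernel of $\Perf(\mO)\to\Perf(C)$. We claim that $\Theta(\mX)=0$. Let $\mX_m$, $m\geq2$, be the thick subcategory generated by $\mO/p$ in the derived category of $\mO/p^m$. Use the periodic resolution of $\mO/p$ with differentials $p$ and $p^{m-1}$. It shows that restriction of scalars $\mX_m\to\mX_{m+1}$ is bijective on $\on{Ext}^i(\mO/p,\mO/p)$ for $i\leq1$ and zero for $i\geq2$. In the colimit we obtain the Ext groups over $\mO$. Since $\mO/p$ generates $\mX$, we have $\mX=\on{colim}\mX_m$.

By adjunction, there is a natural map from $T^{\rm ref}$ to the constant ind-object on $T$, and it is an equivalence on the unit. So the map $\Theta(\mX)\to\Theta(\Perf\mO)=\mathbf1$ factors through the ind-object $(T(\mX_m))_m$ of $\oM$. This ind-object is zero by Lemma \ref{negl}. The induced map $\Theta(\mX)\otimes\Theta(\mX)\to\Theta(\mX)$ is therefore null. It is also an equivalence, because $\mX\otimes\Perf(C)=0$. This proves the claim.

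It follows that $\Theta(\Perf C)=\mathbf1$. Since $C\otimes_\mO C=C$, the restriction of $\Theta$ to $\Cat_C$ is symmetric monoidal. It thus induces a colimit preserving symmetric monoidal functor $\Mot_C\to\Ind(\oM)$. Extend $\Psi$ to $\Ind(\oM)$ by filtered colimits, and put $\Phi=\Psi\Theta$. This is a colimit preserving lax symmetric monoidal functor from $\Mot_C$ to $K(1)$-local $R$-modules, with $\Phi(\mathbf1)=R$.

The unit of $\Ind(\oM)$ is compact, so the dualizable objects of $\Ind(\oM)$ lie in $\oM$. By Lemma \ref{finite}, $\Phi$ restricts to a symmetric monoidal functor $\Mot_C^\sat\to\Perf(R)$.

Such a functor preserves traces of identities. A perfect complex, viewed as an endofunctor of $\Perf(C)$, acts on the unit motive by its Euler characteristic. This proves (a).

For (b), the natural map $f_!\Phi(\mV)\to\Phi(f_!\mV)$ can be tested on underlying objects. So let $N=\ker f$, and let $Y\in\Mot_C$ be the cofibre of $(U\mV)_{hN}\to U(\mV_{hN})$. We must show that $\Phi(Y)=0$. The motives $U\mB$ of saturated categories are compact, and by Proposition \ref{induced} the localizing subcategory they generate contains $Y$. The mapping spectrum from $U\mB$ to $Y$ is the cofibre of
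$$K(\mB^{op}\otimes\mV)_{hN}\longrightarrow K\bigl((\mB^{op}\otimes\mV)_{hN}\bigr),$$
which is $T(1)$-acyclic by (K3). Hence $T(1)\otimes Y=0$. Since $\Phi$ preserves colimits and has $K(1)$-local values, $\Phi(Y)=0$. \qed

\section{The class of a $2$-representation in $E$-theory}

\subsection{The comparison of characters}
Fix $\Phi$ and $R$ as in Theorem \ref{real}, and any $\nu:K(R)\to E$ as in (K1). Then $E$ has height two. For a $2$-representation $\mV$ of $G$ we put
$$e(\mV)=[\Phi(\mV)]\in E^0(BG).$$

\begin{Thm}\label{main}
\leavevmode
\begin{enumerate}
\item[(a)] The map $e$ commutes with restriction along all homomorphisms. It is additive in $G$-stable semiorthogonal decompositions, and multiplicative. It takes the $2$-representation $\mV^{\otimes m}$ of $G\wr\Sigma_m$ to the total power operation $P_m(e(\mV))$.
\item[(b)] If the kernel of $f:H\to G$ is a $p$-group, in particular if $f$ is an inclusion, then $e(f_!\mV)=f_!e(\mV)$.
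\item[(c)] There is a unique ring embedding $\iota:\ZZ[\mu_{p^\infty}]\to D_E$ such that
$$\ch(e(\mV))(g,h)=\iota\bigl(\chi_\mV(g,h)\bigr)$$
for every $G$, every $2$-representation $\mV$ of $G$, and all commuting $g,h\in G$ of $p$-power order.
\end{enumerate}
\end{Thm}

The residue field of $E$ may be large. On the level of characters this does not matter.

\begin{Cor}\label{small}
Let $E'$ be the second Morava $E$-theory over $\overline{\mathbb F}_p$. There is an embedding $\iota:\ZZ[\mu_{p^\infty}]\to D_{E'}$ such that every $\iota\chi_\mV$, restricted to pairs of $p$-power order, is the character of a class in $E'^{\,0}(BG)$.
\end{Cor}

The ring spectrum $K(\Mot_k^\sat)$ is the secondary $K$-theory of $k$, in the motivic form of \cite{HSS}.

\begin{Cor}\label{K2}
For any field $k$ of characteristic $0$ and any prime, $L_{K(2)}K(\Mot_k^\sat)\neq0$, while $L_{T(m)}K(\Mot_k^\sat)=0$ for $m\geq3$.
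\end{Cor}

The nonvanishing was known for $K(K(k))$ \cite{Yu}. It does not pass formally to $K(\Mot_k^\sat)$, since redshift can fail for rigid categories \cite{Ram}.

\begin{proof}[Proof of Theorem \ref{main}]
(a) The class $e$ is induced by a map $(\Cat_k^\sat)^\simeq\to\Omega^\infty E$ of multiplicative $\mathbb E_\infty$-monoids. This gives the claims about restrictions, products and power operations. A $G$-stable semiorthogonal decomposition gives a cofibre sequence of functors $BG\to\Perf(R)$, to which the additivity theorem of $K$-theory applies.

(b) Combine Theorem \ref{real}(b) with (K2).

(c) Let $S(G)$ be the monoid of equivalence classes of $2$-representations of $G$. Then $\chi$ is a $2$-character theory on $S$. Its values generate $\ZZ[\mu_{p^\infty}]$ by Example \ref{2vect}. Let $A$ be an abelian $p$-group and $\mV\in S(A)$. By (b), Theorem \ref{real}(a) and \eqref{avg},
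$$\int_{BA}e(\mV)=e(\mV_{hA})=\rk\Phi(\mV_{hA})=\chi_{\mV_{hA}}(1,1)=\frac1{|A|}\sum_{a,b\in A}\chi_\mV(a,b).$$
This is an equality of integers, so Corollary \ref{criterion} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{small}]
There is a map $E'\to E$, faithfully flat on coefficients, and $D_E=E^0\otimes_{E'^0}D_{E'}$. Since $BG$ is $K(2)$-locally dualizable, we also have $E^0(BG)=E^0\otimes_{E'^0}E'^{\,0}(BG)$. So the cokernel of $\ch$ for $E'$ injects into the cokernel of $\ch$ for $E$. By the Weil pairing, $D_{E'}$ contains all $p$-power roots of unity (\cite{AS}, see \cite[\S8.2]{GK}). As $D_E$ is a domain, $\iota$ takes values in $D_{E'}$. Now apply Theorem \ref{main}(c).
\end{proof}

\begin{proof}[Proof of Corollary \ref{K2}]
The endomorphism ring of the unit motive is $K(k)$. So we have ring maps
$$K(K(k))\to K(\Mot_k^\sat)\to K(R)\to E.$$
The last ring is nonzero and $K(2)$-local. The first is $T(m)$-acyclic for $m\geq3$, since $K$-theory raises height by at most one \cite{CMNN,LMMT}.
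\end{proof}

\begin{Rem}
The condition on the kernel in Theorem \ref{main}(b) cannot be dropped. Let $\ell\neq p$ be a prime, $f:\ZZ/\ell\to1$, and $\mV=\Perf(k)$. Then (c) forces $e(f_!\mV)=\ell$, whereas $f_!1=1/\ell$.
\end{Rem}

\subsection{Higher chromatic levels}
Now let $R$ be a Morava $E$-theory of any height $n$, and let $\nu:K(R)\to E$ be any map as in (K1). Let $V:BG\to\Perf(R)$. The trace of $g\in G$ on $V$ is coherently invariant under the centralizer $C_G(g)$, and so it is a class $\tr_V(g)\in R^0(BC_G(g))$, see \cite{HSS,CCRY}. For commuting elements of $p$-power order we put
$$\chi_V(g_0,g_1,\dots,g_n)=\ch\bigl(\tr_V(g_0)\bigr)(g_1,\dots,g_n)\in D_R.$$
Traces are natural and multiplicative, so this is an $(n+1)$-character theory. Let $F\subset D_R$ be the subring generated by its values.

\begin{Thm}\label{higher}
There is a unique ring embedding $\iota:F\to D_E$ such that $\ch[V]=\iota\circ\chi_V$ for all $G$ and all $V:BG\to\Perf(R)$.
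\end{Thm}

We need a formula for the rank of coinvariants. A more general one has been announced by Carmeli, Cnossen, Ramzi and Yanovski, see \cite{Card,Rag}.

\begin{Lem}\label{rank}
For an abelian $p$-group $A$ and $V:BA\to\Perf(R)$, the $K(n)$-local coinvariants satisfy
$$\rk V_{hA}=\sum_{g\in A}\int_{BA}\tr_V(g).$$
\end{Lem}

\begin{proof}
We work with $K(n)$-local $R$-modules. Let $W$ be the dual of $V$. The norm $\on{Nm}:V_{hA}\to V^{hA}$ is an equivalence, and $V_{hA}$ is dualizable with dual $W^{hA}$. So
$$\Hom(V_{hA},V^{hA})=V^{hA}\otimes W^{hA}=(V\boxtimes W)^{h(A\times A)}.$$
By the construction of the norm \cite[\S4.1]{HL}, $\on{Nm}$ corresponds to the transfer $\Delta_!(\id_V)$ of $\id_V\in\pi_0(V\otimes W)^{hA}$ along the diagonal.

The functional which takes $t\in\Hom(V_{hA},V^{hA})$ to the trace of $\on{Nm}^{-1}t$ is
$$V^{hA}\otimes W^{hA}\xrightarrow{\on{Nm}^{-1}\otimes1}V_{hA}\otimes W^{hA}\to(V\otimes W)_{hA}\xrightarrow{\on{ev}}R_{hA}\to R.$$
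The norm is natural, and commutes with tensoring by the constant module $W^{hA}$. So this composite equals
$$V^{hA}\otimes W^{hA}\xrightarrow{\Delta^*}(V\otimes W)^{hA}\xrightarrow{\on{ev}}R^{hA}\xrightarrow{\int_{BA}}R.$$
Take $t=\on{Nm}$. The double coset formula gives $\Delta^*\Delta_!(\id_V)=\sum_{g\in A}g$ in $\pi_0(V\otimes W)^{hA}$, and $\on{ev}(g)=\tr_V(g)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{higher}]
Let $A$ be an abelian $p$-group. By (K2), Lemma \ref{rank}, and \eqref{int} for $R$, we have equalities of integers
$$\int_{BA}[V]=\rk V_{hA}=\frac1{|A|}\sum_{\alpha\in A^{n+1}}\chi_V(\alpha).$$
Apply Corollary \ref{criterion}, with $\Omega$ the fraction field of $D_R$.
\end{proof}

\section{Some further questions}

\subsection{Brauer induction}
Corollary \ref{small} is an integrality statement for $2$-characters. For ordinary characters, the sharpest statement of this kind is Brauer's induction theorem.

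\medskip\noindent
{\bf Question 1:} Is the $2$-character of every saturated $2$-representation an integer combination of $2$-characters induced from cocycles on subgroups?

\subsection{Higher categories}
Theorem \ref{higher} concerns actions on module spectra. We have not proved its analogue for actions on fully dualizable $k$-linear $n$-categories with $n\geq2$. Our method would require a version of Theorem \ref{real} at height $n$.

\medskip\noindent
{\bf Question 2:} Is there such a realization? In particular, does the $3$-character of an action of $G$ on a fusion category come from the third Morava $E$-theory of $BG$?

\end{document}
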